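# The topology of the primitive dual of a solvable Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the topology of $\operatorname{Prim}C^*(G)$ for every connected solvable Lie group $G$, of type I or not. A primitive ideal is a limit of others exactly when their inducing data have a geometric limit that satisfies an explicit Bohr–Sommerfeld condition. It follows that convergence of representations always implies convergence of coadjoint orbits, and that the converse holds up to a uniformly bounded twist. For exponential groups this gives a short proof of the Leptin–Ludwig theorem.

## 1. Introduction

Iglesias-Zemmour and Ziegler [IZ] completed a symplectic version of Mackey's normal subgroup analysis. Their guiding principle, due to Kirillov, is that the spectrum of a unitary representation should be visible in the image of a moment map. Their non-exponential solvable examples show that the dictionary needs corrections. The basic test of the principle is Kirillov's problem of describing the topology of the dual by means of orbits. We solve this problem for all connected solvable Lie groups.

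Throughout, $G$ is connected, simply connected and solvable, and $N=[G,G]$. Simple connectivity is harmless, since the primitive dual of a quotient of $G$ is a closed subspace of $\operatorname{Prim}(G)$. We write $\prec$ for weak containment.

For $x\in\mathfrak g^*$, let $\chi_x$ be the character of $G_x^0$ with differential $ix$, and put
$$\bar G_x=\{g\in G_x:[g,G_x]\subset\ker\chi_x\}.$$
A *rigged point* is a pair $p=(x,\chi)$, where $\chi$ is a character of $\bar G_x$ extending $\chi_x$. Building on [AK], Pukanszky attached to $p$ a factor representation $T(p)$. He proved that $p\mapsto\ker T(p)$ maps onto $\operatorname{Prim}(G)$, and that its fibres, the *generalized orbits*, each lie over a single coadjoint quasi-orbit ([P1, P2]; see [BB, §2]).

### Previous results

The orbit bijection is a homeomorphism for nilpotent groups (Brown [Br]) and for exponential groups (Leptin and Ludwig [LL]). Beyond these, the topology was known for special families, notably semidirect products of abelian groups [W1] and diamond groups [Lu, Po]. For general $G$, it was known that $p\mapsto\ker T(p)$ is continuous over each quasi-orbit [P2], and that points are locally closed [MR]. Beltiţă and Beltiţă [BB] note that "no appropriate topology has been identified" on the set of all generalized orbits.

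### New results

Let $\mathcal F_m$ be the Fock space of $\mathbb C^m$, with its usual basis $(e_k)_{k\in\mathbb N^m}$, where $\mathbb N=\{0,1,\dots\}$. Let $\mathcal S_m\subset\mathcal F_m\subset\mathcal S_m'$ be the Schwartz vectors and the tempered distributions. The scalars $\mathbb T$ and the Weyl operators $\tau(w)$ generate the Heisenberg group $\mathbb H_m$. Adjoining the rotations $R(t)e_k=t^ke_k$ gives the oscillator group $O_m=\mathbb T^m\ltimes\mathbb H_m$.

In §2 we write $T(p)$ explicitly as
$$T(p)=\operatorname{Ind}_{E_p}^G\theta_p,\qquad \theta_p:E_p\to O_{m(p)}.$$
Let $\Gamma_p\subset G\times O_{m(p)}$ be the graph of the homomorphism $\theta_p$.

**Definition.** A closed subgroup $\Gamma\subset G\times O_m$ is *incident* with $p$ if there is a nonzero continuous linear map $B:\mathcal S_{m(p)}\to\mathcal S'_m$ such that
$$oB=B\,\theta_p(g)\qquad\text{for all }(g,o)\in\Gamma\text{ with }g\in E_p.$$

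For the limit groups below, Lemma 6 turns this into a finite-dimensional Bohr–Sommerfeld condition. When $m=m(p)=0$, it says that two characters agree wherever both are defined.

**Theorem A.** *Let $\Sigma$ be a $G$-invariant set of rigged points. Then $\ker T(p)$ lies in the closure of $\{\ker T(q):q\in\Sigma\}$ if and only if there are $q_n\in\Sigma$, with $m(q_n)$ constant, whose graphs $\Gamma_{q_n}$ converge in the Chabauty topology to a subgroup incident with $p$.*

For a unitary representation $U$, put
$$\operatorname{Sp}(U)=\{x\in\mathfrak g^*:T(x,\chi)\prec U\text{ for some }\chi\}.$$

**Theorem B.**

(a) *There is a compact set $\Pi\subset\mathfrak n^\perp$, depending only on $G$, with the following property. Let $\Sigma$ be a $G$-invariant set of rigged points, let $X$ be its projection to $\mathfrak g^*$, and let $U$ be weakly equivalent to $\{T(q):q\in\Sigma\}$. Then*
$$\operatorname{Sp}(U)\subset\overline X\subset\operatorname{Sp}(U)+\Pi.$$
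*In particular, the map from $\operatorname{Prim}(G)$ to the space of coadjoint quasi-orbits is continuous.*

(b) *Let $L\subset G$ be a closed connected subgroup, and let $\operatorname{res}:\mathfrak g^*\to\mathfrak l^*$ be restriction. For all unitary representations $U$ of $G$ and $V$ of $L$,*
$$\operatorname{Sp}(U|_L)\subset\overline{\operatorname{res}\operatorname{Sp}(U)},\qquad
\operatorname{Sp}(\operatorname{Ind}_L^GV)\subset\overline{G\cdot\operatorname{res}^{-1}\operatorname{Sp}(V)}.$$

For exponential $G$, the continuity in (a) is the difficult half of Kirillov's conjecture, proved in [LL]. Theorem 8 below also gives the exact supports of $T(q)|_L$ and of representations induced from $L$.

**Example.** Convergence of orbits alone cannot describe the topology. Let $\mathbb R$ act on the five-dimensional Heisenberg group by rotations with frequencies $2$ and $3$. The resulting diamond group has the representations
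$$e^{i\hbar c}\,\tau(\sqrt\hbar\,w)\,R(e^{2is},e^{3is}).$$
As $\hbar\downarrow0$, their orbits converge to the point orbit of the character $e^{ias}$ for every $a\ge0$. The representations converge to that character only for $a\in2\mathbb N+3\mathbb N$. Even the integral value $a=1$ is missing.

### Method and conventions

We first make every $T(q)$ quasi-regular on a larger group. We then extend a weakly contained representation to a system of imprimitivity over the space of closed subgroups. This replaces weak containment by actual containment, to which Mackey's analysis applies step by step.

Varying subgroups go back to Fell [Fe], and restriction to isotropy groups was used by Sauvageot [Sa]. Related groupoids occur in [Mo] and, for discrete groups, in [Hu]. Souriau's barycentric decomposition and Kœnig's theorem, which [IZ] generalizes, enter in §§2, 3 and 8.

Groups are second countable, Hilbert spaces are separable, and $L^2$ of a manifold means half-densities. The Chabauty space $\operatorname{Sub}(H)$ is compact and metrizable. We use these standard facts [Fe; W2, App. H]:

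- Induction, restriction and tensor products preserve weak containment.
- If $\Gamma_n\to\Gamma$, then $L^2(H/\Gamma)\prec\{L^2(H/\Gamma_n)\}$.
- Haar measures can be chosen continuously on $\operatorname{Sub}(H)$, and $\Delta_\Gamma(\gamma)$ is jointly continuous.

For a group with a distinguished central circle $\mathbb T$, a representation is *genuine* if $t\in\mathbb T$ acts by the scalar $t$. A linear form is genuine if it is $1$ on the generator of $\operatorname{Lie}\mathbb T$. We write $\lambda(\Gamma)$ for the genuine part of $L^2(H/\Gamma)$.

## 2. The inducing data

Fix ideals $0=\mathfrak n_0\subset\dots\subset\mathfrak n_r=\mathfrak n$ of $\mathfrak g$ with irreducible quotients $V_i$. Each $V_i$ is a real or complex line on which $G$ acts by scalars and $N$ acts trivially. Put $N_i=\exp(\mathfrak n_i)\times\mathbb T$.

Let $p=(x,\chi)$ and $u=x|_{\mathfrak n}$. Extend $x$ to a genuine form for $G\times\mathbb T$. We construct closed subgroups
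$$G\times\mathbb T=H_0\supset\dots\supset H_r\supset G_u\times\mathbb T,\qquad 1=K_0\subset\dots\subset K_r$$
with the following properties.

1. $H_i\cap N_r$ is connected. The group $K_i\subset N_i$ is connected and normal in $H_i$. Also $x|_{\mathfrak k_i}=0$ and $K_ix=x+\mathfrak h_i^\perp$.
2. $P_i=(H_i\cap N_i)/K_i$ is a Heisenberg group with centre $\mathbb T$. As an $H_i$-module, $P_i/\mathbb T$ is a symplectically orthogonal sum of some of the planes $V_j$.

Given stage $i$, let $P'=(H_i\cap N_{i+1})/K_i$. It acts trivially on $\mathbb T$ and on $P_i/\mathbb T$, hence by inner automorphisms on $P_i$. So $P'=P_iC$, where $C$ is the centralizer of $P_i$ in $P'$. The group $C$ is normal in $H_i/K_i$, and $C/\mathbb T$ is a subspace of $V_{i+1}$.

If $C$ is nonabelian, it is a three-dimensional Heisenberg group, and we put $H_{i+1}=H_i$ and $K_{i+1}=K_i$.

If $C$ is abelian, let $\psi$ be its character with differential $ix$. Let $H_{i+1}$ be the stabilizer of $\psi$ in $H_i$, and define $K_{i+1}$ by $K_{i+1}/K_i=\ker\psi$. Then $P_{i+1}\cong P_i$. The nilpotent group $H_i\cap N_r$ moves $\psi$ by translations, so its stabilizer is connected. Since $\operatorname{Lie}C$ is an abelian ideal, the $(\ker\psi)$-orbit of $x|_{\mathfrak h_i}$ consists of all forms agreeing with $x$ on $\mathfrak h_{i+1}$. This gives property 1.

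Now put $\bar H=H_r/K_r$ and $P=P_r$. Let $D\subset\bar H$ be the stabilizer of $x|_{\operatorname{Lie}P}$. Since $P$ is transitive on its genuine forms,
$$\bar H=DP,\qquad D\cap P=\mathbb T,\qquad D/\mathbb T\text{ is abelian}.$$
The stabilizer of $x$ in $\bar H$ is therefore the centralizer of $D^0$ in $D$. By property 1, it is also the image of $G_x\times\mathbb T$. The connected group $N_x\supset[G_x,G_x]$ maps into $\mathbb T$ by $\chi_x$. Hence the image $M$ of $\bar G_x\times\mathbb T$ satisfies
$$M=\text{the centre of the centralizer of }D^0\text{ in }D,\tag{2.1}$$
and $\chi$ defines a genuine character of $M$. In particular, $M$ contains the centres of $D$ and $D^0$.

For $w\in\mathbb C^m$, define $\varphi_w\in(\operatorname{Lie}O_m)^*$ by
$$i\varphi_w(Y)=\langle Y\tau(w)e_0,\tau(w)e_0\rangle.$$
We normalize $\tau$ so that the $j$th number operator has expectation $|w_j|^2$ in this state.

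Identify $P$ with $\mathbb H_m$ so that the planes $V_j$ are the coordinate axes and $x=\varphi_0$ on $\operatorname{Lie}P$. Then $D$ acts on $P$ by rotations $R(\mu(\cdot))$. Here $\mu:G\to\mathbb T^m$ is a homomorphism whose components are unitary parts of root characters of $G$. We call $\mu$ the *type* of $p$. There are finitely many types.

Let $E_p\times\mathbb T$ be the preimage of $MP$, so that $E_p=\bar G_x(H_r\cap N)$. Define $\theta_p$ by pulling back
$$dh\longmapsto\chi(d)R(\mu(d))h\qquad(d\in M,\ h\in P).$$
It is unique up to conjugation by a rotation, and the construction commutes with conjugation by $G$.

This is Vergne's construction of a positive $G_u$-invariant polarization at $u$, with the holomorphic induction written in Fock space. Thus $\operatorname{Ind}_{E_p}^{\bar G_xN}\theta_p$ is the Auslander–Kostant extension of the Kirillov representation of $N$, and $\operatorname{Ind}_{E_p}^G\theta_p$ is Pukanszky's $T(p)$.

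We need three further properties.

**(2.2)** *The restriction of $\operatorname{Ind}_{MP}^{\bar H}\theta_p$ to $MP$ contains $\theta_p$.*

Indeed, $MP$ is normal, and by (2.1) the open subgroup $D^0MP$ preserves the class of $\theta_p$. The sections supported on that subgroup form a multiple of $\theta_p$.

**(2.3)** *On $\mathfrak e_p$ we have $x=\varphi_0\circ d\theta_p$. If $y\in\mathfrak g^*$ equals some $\varphi_w\circ d\theta_p$ on $\mathfrak e_p$, then $y\in Gx$.*

The first statement holds by construction. For the second, act by $H_r\cap N$ to make $w=0$. Then $y$ agrees with $x$ on $\mathfrak k_r$, on $\operatorname{Lie}P$, and on the centre of $\operatorname{Lie}D$. Since $D^0$ is a central extension of an abelian group by $\mathbb T$, an element of $D^0$ makes them agree on $\mathfrak h_r$. Property 1 finishes the proof.

In a simply connected solvable group, regard the roots as homomorphisms to $\mathbb C$. Call an element of the group or Lie algebra *small* if all roots have imaginary part in $(-\pi,\pi)$ there. The exponential map is a diffeomorphism between the two sets of small elements ([D1], or induction along a flag of ideals).

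**(2.4)** *If $g\in E_p$ is small in $G$, then $\log g\in\mathfrak e_p$. In particular, $E_pN$ is closed.*

Write $g=g_1n$ with $g_1=\exp Y\in\bar G_x$ small and $n\in H_r\cap N$. The operator $(e^{\operatorname{ad}^*Y}-1)/\operatorname{ad}^*Y$ is invertible, so $Y\in\mathfrak g_x$. Hence $g$ is a small element of the simply connected group $E_p^0$.

## 3. Passing to quasi-regular representations

Fix a continuous homomorphism $\mu:G\to\mathbb T^m$, and put
$$G^+=\{(g,o)\in G\times O_m:o\in R(\mu(g))\mathbb H_m\},\qquad N^+=N\times\mathbb H_m.$$
For $E\subset G$, let $E^+$ be its preimage. Embed $G\times\mathbb T$ in $G^+$ by $(g,t)\mapsto(g,t^{-1}R(\mu(g)))$. Then the conjugate Fock representation $F(g,o)=\bar o$ is genuine.

**Lemma 1.** *The operation $U\mapsto F\otimes U$ on representations of $G$ preserves and reflects weak containment. If $E\subset G$ is closed and $\theta:E\to O_m$ has graph $\Gamma\subset G^+$, then*
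$$\lambda(\Gamma)\cong F\otimes\operatorname{Ind}_E^G\theta.$$

*Proof.* A Gaussian in $L^1(\mathbb H_m)$ acts in $F$ as the projection onto the vacuum. Its convolution with $f\in L^1(G)$ lies in $L^1(G^+)$ and acts in $F\otimes U$ with norm $\|U(f)\|$. So weak containment is reflected.

Next, $E^+=\Gamma\ltimes\mathbb H_m$. The genuine part of $L^2(E^+/\Gamma)=L^2(\mathbb H_m)$ is $\bar{\mathcal F}_m\otimes\mathcal F_m$, realized by the coefficients $h\mapsto\langle hv',v\rangle$. On it, $(g,o)$ acts by $\bar o\otimes\theta(g)$. Now induce to $G^+$. ∎

Fix an open Euclidean ball $\mathfrak b$ about $0$ in $G/N$, all of whose preimages in $G^+/\mathbb T$ are small. Call a closed subgroup $\Gamma\subset G^+$ *tame* if each of its elements over $\mathfrak b$ lies in $\exp(\operatorname{Lie}\Gamma)$.

If $\Gamma$ is tame, then $\Gamma\cap N^+$ is connected. Also $\Gamma N^+$ is closed, because its image in $G/N$ coincides with a subspace near $0$.

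By (2.4), every $E_p^+$ is tame, and so is $\Gamma_q$ for $q$ of type $\mu$. Conjugates of tame groups are tame. Since logarithms over $\mathfrak b$ are unique modulo $\operatorname{Lie}\mathbb T$, the intersection of two tame groups is tame when one contains $\mathbb T$.

**Lemma 2.** *Let $\Gamma_n$ be tame, with $\Gamma_n\to\Gamma$ and $\operatorname{Lie}\Gamma_n\to\mathfrak c$. Then $\mathfrak c\subset\operatorname{Lie}\Gamma$. If $\operatorname{Lie}\mathbb T\not\subset\mathfrak c$, then $\Gamma$ is tame, $\operatorname{Lie}\Gamma=\mathfrak c$, and $\Gamma\cap\mathbb T=1$.*

*Proof.* The inclusion is clear. Let $\gamma\in\Gamma$ lie over $\mathfrak b$, and write $\gamma=\lim\exp Y_n$ with $Y_n\in\operatorname{Lie}\Gamma_n$. The $Y_n$ converge modulo $\operatorname{Lie}\mathbb T$. If they were unbounded, normalizing them would give $\operatorname{Lie}\mathbb T\subset\mathfrak c$. Thus $\gamma\in\exp\mathfrak c$. The conclusions follow because $\mathfrak c$ injects into $\operatorname{Lie}(G^+/\mathbb T)$. ∎

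In particular, a limit of tame groups that meets $\mathbb T$ trivially is tame.

## 4. From weak containment to containment

In §§4–5, $H$ is a solvable Lie group with a central circle. It need not be connected. We use two standard facts about systems of imprimitivity.

**(S1)** A system based on a standard Borel $H$-space $X$ is realized on the sections of an equivariant Hilbert bundle:
$$(U(g)\xi)(s)=r(g,s)^{1/2}\,g\cdot\xi(g^{-1}s).$$
On an invariant conull set, the bundle action and the Radon–Nikodym cocycle $r$ can be chosen to satisfy their identities everywhere. Almost equivariant maps can likewise be made equivariant [Zi, App. B]. The stabilizer $H_s$ acts on the fibre by the *isotropy representation* $\rho_s$, and
$$(U(\gamma g)\xi)(s)=r(\gamma,s)^{1/2}\rho_s(\gamma)(U(g)\xi)(s)\qquad(\gamma\in H_s).\tag{4.1}$$
By Fubini's theorem, this formula determines $\rho_s$ almost everywhere, independently of the realization.

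**(S2)** Push a system forward along an equivariant map $X\to Y$. For almost every $y$, the isotropy representation $\rho_y$ is the representation of $H_y$ on sections of the original bundle over the fibre $X_y$.

To see this, replace the fibre measures $\eta_y$ by $\int g^{-1}\eta_{gy}\,f(g)\,dg$, with $f>0$ integrable. This does not change their classes almost everywhere, and makes those classes strictly equivariant. Then integrate along the fibres.

Let $\mathcal Z\subset\operatorname{Sub}(H)$ be conjugation invariant. We say that a genuine representation $\pi$ is *carried by* $\mathcal Z$ if it is contained in a genuine $U$ which has a system of imprimitivity and an equivariant Borel map $s\mapsto\Gamma_s$ such that, almost everywhere,
$$\Gamma_s\in\mathcal Z,\qquad\Gamma_s\subset H_s,\qquad\rho_s(\Gamma_s)=1.$$
Necessarily $\Gamma_s\cap\mathbb T=1$. By (S2), we may always take the base to be $\operatorname{Sub}(H)$ and $\Gamma_s=s$.

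**Proposition 3.** *Let $H$ act analytically on a manifold $\Omega$ with countably many components. Let $\mathcal Z$ be the closure of the set of stabilizers. Then every genuine $\pi\prec L^2(\Omega)$ is carried by $\mathcal Z$.*

*Proof.* For $\gamma\in\Gamma$, let $\delta(\Gamma,\gamma)>0$ be the factor by which $\gamma$ acts on half-densities at the base point of $H/\Gamma$. It is the square root of a ratio of modular functions, so it is jointly continuous.

For almost every $s\in\Omega$, each $\gamma\in H_s$ acts on half-densities at $s$ by $\delta(H_s,\gamma)$. Indeed, the orbits foliate an open conull set. Their holonomy is represented by countably many local diffeomorphisms, and each of these has derivative $1$ at almost all its fixed points.

The map $s\mapsto H_s$ makes the genuine part of $L^2(\Omega)$ a representation $\Lambda$ of $C(\mathcal Z)\rtimes H$. Since $\mathcal Z$ is compact, its image contains $\Lambda(C^*(H))$, through which $\pi$ factors. By the extension theorem [D2, 2.10.2], there is a representation $U$ of $\Lambda(C(\mathcal Z)\rtimes H)$ whose restriction to $H$ contains $\pi$. It is a genuine system of imprimitivity based on $\mathcal Z$.

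For $f,f_1\in C_c(H)$, define $a\in C_c(\mathcal Z\times H)$ by
$$a(\Gamma,g)=\int_\Gamma f_1(\gamma)\bigl(f(\gamma^{-1}g)-\delta(\Gamma,\gamma)f(g)\bigr)\,d\gamma.$$
The statement about half-densities gives $\Lambda(a)=0$. Hence $U(a)=0$. By (4.1), for every $\xi$ and almost every $\Gamma$,
$$\int_\Gamma f_1(\gamma)\bigl(r(\gamma,\Gamma)^{1/2}\rho_\Gamma(\gamma)-\delta(\Gamma,\gamma)\bigr)\,d\gamma\ \cdot\ (U(f)\xi)(\Gamma)=0.$$
Let $f,f_1,\xi$ run through countable dense sets. For almost every $\Gamma$, it follows that each $\rho_\Gamma(\gamma)$ with $\gamma\in\Gamma$ is a positive scalar. Being unitary, it equals $1$. ∎

## 5. One step of Mackey's analysis

**Lemma 4.** *If a solvable Lie group $J$ acts smoothly on $\Omega$, then $L^2(J/J_s)\prec L^2(\Omega)$ for every $s\in\Omega$.*

*Proof.* Let $W$ be the normal space to the orbit at $s$. Take a compactly supported smooth half-density on the normal bundle $J\times_{J_s}W$. Shrink it by a factor $\varepsilon$ along the fibres, and transport it to $\Omega$ by a tubular neighbourhood of a sufficiently large compact piece of the orbit.

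As $\varepsilon\to0$, the rescaled action tends to its linearization. The matrix coefficients therefore converge, uniformly on any prescribed compact subset of $J$. Hence $\operatorname{Ind}_{J_s}^JL^2(W)\prec L^2(\Omega)$. Finally, $1\prec L^2(W)$ because $J_s$ is amenable. ∎

Let $N_H\supset\mathbb T$ be a closed connected nilpotent normal subgroup of $H$, with $N_H/\mathbb T$ simply connected. Call a closed subgroup $\Gamma$ *regular* if
$$\Gamma\cap\mathbb T=1,\qquad\Gamma\cap N_H\text{ is connected},\qquad\Gamma N_H\text{ is closed}.$$

Let $A$ be a closed connected abelian normal subgroup of $H$, with $\mathbb T\subset A\subset N_H$. Assume that $H$ acts on $A/\mathbb T$ by real or complex scalars $\alpha(h)$, with $\alpha(N_H)=1$. A genuine character $\psi$ of $A$ is *compatible* with $\Gamma$ if it is trivial on $\Gamma\cap A$. In that case, put
$$\Gamma_\psi=\Gamma\cap H_\psi,\qquad\Gamma^\psi=\Gamma_\psi\ker\psi.$$

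**Lemma 5.** *In (a) and (b), let $\Gamma$ be regular and compatible with $\psi$.*

(a) *The group $\Gamma^\psi/\ker\psi$ is regular in $H_\psi/\ker\psi$, relative to $(N_H\cap H_\psi)/\ker\psi$.*

(b) *We have $\lambda(\Gamma^\psi)\prec\lambda(\Gamma)$ as representations of $H$.*

(c) *Let $\pi_1$ be a representation of $H_\psi$ in which $A$ acts by $\psi$. If $\operatorname{Ind}_{H_\psi}^H\pi_1$ is carried by a set $\mathcal Z$ of regular groups, then $\pi_1$, as a representation of $H_\psi/\ker\psi$, is carried by*
$$\{\Gamma^\psi/\ker\psi:\Gamma\in\mathcal Z\text{ compatible with }\psi\}.$$

*Proof.* For regular $\Gamma$, put $Q=\Gamma\cap N_H$. The image $V_\Gamma$ of $\Gamma\cap A$ in $A/\mathbb T$ is a subspace. So the compatible characters form an affine space $\Psi$, on which $Q$ acts by translations.

(a) The map $\Gamma/Q\to\Gamma N_H/N_H$ is a homeomorphism onto a closed group, and the connected subgroup $QA\supset\mathbb T$ of $N_H$ is closed. Hence $J=\Gamma A$ is closed.

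The group $\Gamma^\psi$ is the kernel of the genuine character $\gamma a\mapsto\psi(a)$ of $J\cap H_\psi$. So it is closed and meets $\mathbb T$ trivially. Its intersection with $N_H$ is the connected group $Q_\psi\ker\psi$.

Finally, $\Gamma_\psi Q$ is the stabilizer in $\Gamma$ of the affine subspace $Q\psi$, so it is closed. Therefore $\Gamma_\psi N_H$ is closed, and so is $\Gamma^\psi(N_H\cap H_\psi)=\Gamma_\psi N_H\cap H_\psi$.

(b) Fourier transformation on $A/(\Gamma\cap A)$ gives
$$L^2(J/\Gamma)_{\rm genuine}\cong L^2(\Psi),\tag{5.1}$$
where $A$ acts by multiplication and $\Gamma$ acts geometrically. This is also the genuine part of $L^2(\Psi\times\mathbb T)$ for the action
$$\gamma a\cdot(\psi',t)=(\gamma\psi',\psi'(a)^{-1}t).$$
The stabilizer of $(\psi,1)$ is $\Gamma^\psi$. Apply Lemma 4 and induce to $H$.

(c) Let $U\supset\operatorname{Ind}\pi_1$ carry a system as in the definition, based on $X=\operatorname{Sub}(H)$. Let $X\to Y$ be its ergodic decomposition under $A$, so that $Y$ is an $H/A$-space. Since $L^\infty(Y)$ commutes with $U(A)$, we obtain a second system for $U$, based on $Y\times\hat A$.

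Both systems have the same push-forward to $Y$. By (S2), its isotropy representation $\rho_y$ has two realizations. One is on sections over $X_y$. The other is on sections over $\hat A$, and is the spectral decomposition of $\rho_y|_A$.

Fix a typical $y$. By ergodicity, $J=\Gamma A$ and $\Gamma\cap A$ are the same for almost all $\Gamma\in X_y$. We claim that, for such a $\Gamma$, almost every $\psi'$ lies in $\Psi$ and $\Gamma_{\psi'}$ acts trivially on the fibre at $(y,\psi')$.

*Case 1: $\alpha(J)=1$.* Then $\Gamma$ acts on $\Psi$ by translations, so all points have the same stabilizer
$$\Gamma^\flat=\{\gamma\in\Gamma:[\gamma,A]\subset\Gamma\cap A\}.$$
This group is unchanged when $\Gamma$ is conjugated by $A$, so it is essentially constant on $X_y$. It acts trivially on almost every fibre over $X_y$. Hence $\rho_y(\Gamma^\flat)=1$. Since $\Gamma\cap A\subset\Gamma^\flat$, the claim follows.

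*Case 2: some $g\in J$ has $\alpha(g)\ne1$.* Write $g=\gamma a$. For $b\in A$, we have $b^{-1}gb\in\Gamma\mathbb T$ exactly when
$$a+(1-\alpha(g)^{-1})b\in V_\Gamma\quad\text{in }A/\mathbb T.$$
This has a unique solution $b$ modulo $V_\Gamma$. Thus each $A$-orbit meets the Borel set $\{\Gamma:g\in\Gamma\mathbb T\}$ exactly once, and the stabilizer of $\Gamma$ in $J$ is $\Gamma\mathbb T$.

By ergodicity, $X_y$ is essentially the single orbit $J/\Gamma\mathbb T$. The imprimitivity theorem shows that $\rho_y|_J$ is a multiple of (5.1), where the claim is evident.

In both cases $\Gamma^{\psi'}$ depends only on $(y,\psi')$, measurably and equivariantly. It acts trivially on the fibre, since $\ker\psi'$ does too.

Now restrict the second system to $Y\times H\psi$ and take its fibre over $\psi\in H\psi\cong H/H_\psi$. By the imprimitivity theorem, this representation of $H_\psi$ contains $\pi_1$. By (S2), it has the required system of imprimitivity. ∎

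## 6. The oscillator group

### The Bohr–Sommerfeld condition

Let a Lie group $Z$ act on $\mathcal F_d$ through $O_d$. Let $Z_0\supset[Z,Z]$ be a closed connected subgroup acting through $\mathbb H_d$. Assume that no element of $Z_0$ acts as a scalar other than $1$; otherwise there is no nonzero invariant distribution. Call $w$ a *zero* of $Z$ if $\varphi_w$ vanishes on $\operatorname{Lie}Z$.

**Lemma 6.** *After conjugation by a Weyl operator, there is an orthogonal decomposition $\mathbb C^d=W_0\oplus W_1\oplus W_2$, with $W_1\cong\mathbb C^l$, in which $z\in Z$ acts as*
$$z_0\otimes R(\nu(z))\otimes h(z).$$
*Here $\nu:Z/Z_0\to\mathbb T^l$ and $h:Z/Z_0\to\mathbb H(W_2)$ are homomorphisms, and the $\nu_j$ are among the rotation characters of $Z$. Moreover:*

(a) *$Z$ fixes a nonzero tempered distribution if and only if*
$$\text{for some }k\in\mathbb N^l,\qquad\overline{\{\nu(z)^kh(z):z\in Z\}}\cap\mathbb T=\{1\}.\tag{BS}$$

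(b) *If $(w_0,w_1,w_2)$ is a zero, so is $(0,w_1,w_2)$. On $\operatorname{Lie}Z$,*
$$i\varphi_{(0,w_1,w_2)}=\sum_j|w_{1j}|^2d\nu_j+i\varphi_{w_2}\circ dh.\tag{6.1}$$

(c) *If (BS) holds, then $Z$ has a zero.*

*Proof.* After conjugation, $Z_0$ acts as $\tau(I)$ for a real isotropic subspace $I$. Put $W_0=I\oplus iI$. Since $Z$ normalizes $Z_0$, its rotation parts preserve $I$, and the $W_0$-components of its translation parts lie in $I$. So we may take $z_0$ to be the product of an element of $\tau(I)$ and an orthogonal transformation of $I$.

Up to a scalar, $\tau(I)$ fixes exactly one distribution for $W_0$, namely $\beta_0=\int_I\tau(v)e_0\,dv$. Every $z_0$ fixes it.

On $W_0^\perp$, the group acts through the abelian quotient $Z/Z_0$. Let $W_2$ be the fixed space of its rotation parts, and diagonalize them on the complement $W_1$. On each resulting line, commuting motions that include a nontrivial rotation have a common fixed point. Moving these points to $0$ gives the stated form.

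An invariant distribution has the form $\beta_0\otimes\sum_ke_k\otimes\beta_k$, with $\beta_k$ invariant under $\nu^kh$. This proves that (BS) is necessary. Conversely, if a closed subgroup $Z'\subset\mathbb H(W_2)$ meets $\mathbb T$ trivially, then $\lambda(Z')$ is a nonzero multiple of the Fock representation. Evaluation of smooth vectors at the base point gives a nonzero $Z'$-invariant distribution. This proves (a).

Formula (6.1) is immediate. At a zero we have $w_0\in I$, and $Z_0$ moves $w_0$ to $0$ while preserving the set of zeros. This proves (b).

For (c), take $|w_{1j}|^2=k_j$. By (BS), the image of $d(\nu^kh)$ does not contain $\operatorname{Lie}\mathbb T$. So some genuine form $\varphi_{w_2}$ annihilates it. ∎

### The last step of Mackey's analysis

Return to $G^+$, and fix a rigged point $p$ of any type. Put $H_i^+=H_i\mathbb H_m$. The group $K_i$ is normal in $H_i^+$. Define
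$$\Theta(g,o)=\bar o\otimes\theta_p(g)\quad\text{on }E_p^+,\qquad\pi_i=\operatorname{Ind}_{E_p^+}^{H_i^+}\Theta.$$
Then $\Theta$ takes values in $O_d$, where $d=m+m(p)$. The representation $\pi_i$ is trivial on $K_i$, and $\pi_0=F\otimes T(p)$.

Incidence of $\Gamma\subset G^+$ with $p$ means that $\Theta(\Gamma\cap E_p^+)$ fixes a nonzero tempered distribution. For tame $\Gamma$, Lemma 6 decides this, with $Z=\Gamma\cap E_p^+$ and $Z_0=Z\cap N^+$.

**Lemma 7.** *Put $H=H_r^+/K_r$ and $E=E_p^+/K_r$.*

(a) *If $\pi_r$ is carried by $\mathcal Z$, then $\Theta(\Gamma\cap E)$ fixes a nonzero distribution for some $\Gamma\in\mathcal Z$.*

(b) *If $\Gamma\subset H$ is closed and $\Theta(\Gamma\cap E)$ fixes a nonzero distribution, then $\pi_r\prec\lambda(\Gamma)$.*

*Proof.* (a) Let $U\supset\pi_r$ be as in the definition. By (2.2), there is an isometric $E$-map $j$ from $\Theta$ to $U$. For almost every $s$,
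$$\sum_k(1+|k|)^{-d-1}\|(je_k)(s)\|^2<\infty,$$
because the integral of this sum is finite. Thus $\beta_s(v)=\sum_kv_k(je_k)(s)$ is a continuous map from $\mathcal S_d$ to the fibre at $s$. It is nonzero on a set of positive measure.

For each $g\in E$, we have $\beta_s\circ\Theta(g)=r(g,s)^{1/2}g\cdot\beta_{g^{-1}s}$ for almost every $s$. By Fubini's theorem, for almost every $s$ this holds for almost every $g$. Comparing $g$ and $\gamma g$ gives
$$\beta_s\circ\Theta(\gamma)=r(\gamma,s)^{1/2}\beta_s\qquad(\gamma\in\Gamma_s\cap E).$$
The Schwartz seminorms of $\Theta(\gamma^n)v$ grow polynomially as $n\to\pm\infty$. Hence $r(\gamma,s)=1$ when $\beta_s\ne0$. A nonzero component of $\beta_s$ is the required distribution.

(b) Let $P^+=P\,\mathbb H_m\cong\mathbb H_d$, and let $M_0=\ker(\chi|_M)$. Then $H=DP^+$ and $E=M_0\ltimes P^+$. By (2.4), $M_0$ is isomorphic to a closed subgroup of $G/N$. It acts in $\Theta$ by rotations.

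Put $Z=\Gamma\cap E$. We first show that $\Theta\prec L^2(E/Z)$, by Sch'nol's cutoff argument.

Let $\ell(g)$ be the norm of the image of $g$ in $G/N$ plus the norm of the translation part of $\Theta(g)$. This is a proper length function whose balls have polynomially growing volume. Both $E$ and $Z$ are unimodular, since their adjoint eigenvalues have modulus $1$. On $E/Z$, the sublevel sets of $\bar\ell(gZ)=\inf_z\ell(gz)$ therefore also have polynomially growing volume.

Let $\beta$ be the invariant functional, and put $f(gZ)=\beta(\Theta(g)^{-1}e_0)$. This function is nonzero, genuine, and bounded by a polynomial in $\bar\ell$. It is fixed by $M_0$ and by the Gaussian $c\in L^1(P^+)$ that projects onto the vacuum.

For $\varepsilon>0$, the function $f_\varepsilon=e^{-\varepsilon\bar\ell}f$ is in $L^2$, and
$$|gf_\varepsilon-e^{-\varepsilon\bar\ell}gf|\le(e^{\varepsilon\ell(g)}-1)|gf_\varepsilon|.$$
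So, as $\varepsilon\to0$, the unit vectors $f_\varepsilon/\|f_\varepsilon\|$ are asymptotically fixed by $c$, and by $M_0$ uniformly on compact sets. By the Stone–von Neumann theorem, their coefficients converge locally uniformly to $\langle\Theta(\cdot)e_0,e_0\rangle$. This proves $\Theta\prec L^2(E/Z)$.

Lemma 4, applied to $E$ acting on $H/\Gamma$, now gives $\Theta\prec\lambda(\Gamma)|_E$. Hence
$$\pi_r\prec\lambda(\Gamma)\otimes L^2(H/E),\qquad H/E=D/M.$$

It remains to show that $\lambda(\Gamma)\otimes\kappa\prec\lambda(\Gamma)$ for each character $\kappa$ of $D/M$. By Stone–von Neumann, $\lambda(\Gamma)$ is the tensor product of the Fock representation, on which $D$ acts by rotations, with a genuine representation $\rho$ of $D$. Conjugation by $a\in D$ multiplies $\rho$ by the character $[a,\cdot]$. These characters are dense in the dual of $D/\operatorname{centre}(D)$. By (2.1), that dual contains $\kappa$. Thus $\rho\otimes\kappa\prec\rho$, as required. ∎

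## 7. Proof of Theorem A

We prove a more general statement.

**Theorem 8.** *Let $G^+$ act analytically, with tame stabilizers, on a manifold $\Omega$ with countably many components. Then $F\otimes T(p)\prec L^2(\Omega)$ if and only if some Chabauty limit of stabilizers is incident with $p$.*

*Proof.* Let $\mathcal Z$ be the set of limits of stabilizers that meet $\mathbb T$ trivially. By Lemma 2, its members are tame, hence regular relative to $N^+$. For $\Gamma\in\mathcal Z$, put
$$\Gamma_i=(\Gamma\cap H_i^+)K_i.$$
At each abelian step of §2, the hypotheses of §5 hold for
$$H=H_i^+/K_i,\qquad N_H=(H_i^+\cap N^+)/K_i,\qquad A=C.$$
When $\psi$ is compatible with $\Gamma_i/K_i$, we have $(\Gamma_i/K_i)^\psi=\Gamma_{i+1}/K_i$. At the other steps nothing changes.

Suppose $\pi_0=F\otimes T(p)\prec L^2(\Omega)$. By Proposition 3, $\pi_0$ is carried by $\mathcal Z$. Applying Lemma 5(a) and (c) successively, we find that $\pi_r$ is carried by groups of the form $\Gamma_r/K_r$ with $\Gamma\in\mathcal Z$. By Lemma 7(a), one such $\Gamma$ is incident with $p$.

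Conversely, let a limit $\Gamma$ be incident with $p$. Any element of $\Gamma\cap E_p^+$ that acts in $\Theta$ by a scalar must act by $1$. It follows that $\Gamma\in\mathcal Z$. It also follows that compatibility holds at every step, since $\mathbb TK_{i+1}$ acts in $\Theta$ by $\psi$. Lemmas 7(b) and 5(a),(b), with induction in stages, give
$$F\otimes T(p)\prec\lambda(\Gamma_r)\prec\dots\prec\lambda(\Gamma_0)=\lambda(\Gamma)$$
as representations of $G^+$. Finally, $\lambda(\Gamma)\prec L^2(\Omega)$ by Lemma 4 and Fell's continuity theorem. ∎

*Proof of Theorem A.* There are finitely many types, and closure commutes with finite unions. We may therefore assume that all $q\in\Sigma$ have one type $\mu$.

Choose a countable subfamily weakly equivalent to $\{T(q):q\in\Sigma\}$, and let $\Omega$ be the disjoint union of the corresponding spaces $G^+/\Gamma_q$. Since $\theta_q(E_q\cap N)\mathbb T=\mathbb H_m$, we have $G^+=(G\times\mathbb T)\Gamma_q$. So every stabilizer is a graph $\Gamma_{gq}$ with $g\in G$, up to conjugation by a rotation. Rotations form a compact group and do not affect incidence. Lemma 1 and Theorem 8 now give the necessity of the criterion.

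For sufficiency, apply the same two results to $\Omega=\bigsqcup_nG^+/\Gamma_{q_n}$. ∎

## 8. Proof of Theorem B

Every genuine linear form on $\mathfrak g^+$ is uniquely $y-\varphi_w$, with $y\in\mathfrak g^*$ and $w\in\mathbb C^m$. Indeed, its restriction to $\operatorname{Lie}\mathbb H_m$ determines $w$. This is Kœnig's decomposition, and $y$ depends continuously and equivariantly on the form.

**Lemma 9.** *Suppose that tame groups $\Gamma_n$ converge to a group $\Gamma$ incident with $p=(x,\chi)$. Then, along a subsequence, there are forms $y_n-\varphi_{w_n}$ annihilating $\operatorname{Lie}\Gamma_n$ such that $y_n$ converges to a point of $Gx$.*

*Proof.* By Lemma 2, $\Gamma$ is tame, and along a subsequence $\operatorname{Lie}\Gamma_n\to\operatorname{Lie}\Gamma$. By Lemma 6, $\Gamma\cap E_p^+$ has a zero. In other words, some form $\varphi_{w'}\circ d\theta_p-\varphi_w$ on $\mathfrak e_p^+$ vanishes on $\mathfrak e_p^+\cap\operatorname{Lie}\Gamma$.

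Extend it to a form $y-\varphi_w$ on $\mathfrak g^+$ that vanishes on $\operatorname{Lie}\Gamma$. By (2.3), $y\in Gx$. This form is a limit of forms annihilating $\operatorname{Lie}\Gamma_n$, which we rescale to be genuine. ∎

**The first inclusion in (a).** Let $T(x,\chi)\prec U$. Apply Theorem A, pass to a subsequence of constant type, and apply Lemma 9. By (2.3), each $y_n$ lies in the coadjoint orbit underlying $q_n$. Hence $x\in\overline X$.

In particular, the primitive ideals lying over a closed invariant subset of $\mathfrak g^*$ form a closed set. This is the asserted continuity.

**Part (b).** Every representation is weakly equivalent to a countable family of representations $T(q)$. As before, we may treat one type at a time.

For induction, let $q$ be a rigged point of $L$. Its type extends to $G$, because the roots of $L$ are restrictions of roots of $G$. By (2.4) for $L$, the graph $\Gamma_q$ is tame in $G^+$. By Lemma 1,
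$$\lambda(\Gamma_q)=F\otimes\operatorname{Ind}_L^GT(q).$$
If $y-\varphi_w$ annihilates $\operatorname{Lie}\Gamma_q$, then (2.3) for $L$ places $\operatorname{res}y$ in the orbit underlying $q$. Theorem 8 and Lemma 9, applied to the union of the spaces $G^+/\Gamma_q$, give the claim.

For restriction, let $q$ be a rigged point of $G$, and let $L^+$ act on $G^+/\Gamma_q$. The genuine part of the resulting representation is $F\otimes T(q)|_L$. The stabilizers $L^+\cap g\Gamma_qg^{-1}$ are tame in $L^+$, provided the ball for $L$ is chosen to map into $\mathfrak b$.

A genuine form annihilating the Lie algebra of such a stabilizer extends to a form on $\mathfrak g^+$ annihilating $\operatorname{Ad}(g)\operatorname{Lie}\Gamma_q$. By (2.3), its $\mathfrak l^*$-component is the restriction of a point of the orbit underlying $q$. Now apply Theorem 8 and Lemma 9 to $L$.

**The second inclusion in (a).** Let $x=\lim x_n$, with $q_n=(x_n,\chi_n)\in\Sigma$. Pass to a subsequence of constant type along which $\Gamma_{q_n}\to\Gamma$ and the Lie algebras converge. By (2.3), the genuine form $x-\varphi_0$ annihilates the limit of the Lie algebras. By Lemma 2, that limit is $\operatorname{Lie}\Gamma$, and $\Gamma$ is tame.

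Choose any rigging $p=(x,\chi)$. Put $Z=\Gamma\cap E_p^+$ and $Z_0=Z\cap N^+$. The origin is a zero of $Z$ acting by $\Theta$. So no element of the connected group $Z_0$ acts as a nontrivial scalar, and Lemma 6 applies. In its coordinates, there is a zero $(0,w_1,w_2)$.

The closure of $h(Z)\mathbb T$ is abelian. Choose a genuine character $\epsilon$ of it whose differential is the restriction of $i\varphi_{w_2}$. Put
$$k_j=\lfloor|w_{1j}|^2\rfloor,\qquad\kappa=\epsilon\circ(\nu^kh).$$
Then $\kappa$ is a character of the closed subgroup $\bar Z=Z/Z_0$ of $G/N$. By (6.1),
$$d\kappa=\sum_j(k_j-|w_{1j}|^2)\,d\nu_j.$$

The coefficients lie in $[-1,0]$, their number is at most $\dim\mathfrak n$, and the $\nu_j$ are restrictions of characters from a fixed finite list. So, on $\bar Z^0$, the character $\kappa$ agrees with a character of $G/N$ whose differential is uniformly bounded.

Their quotient is a character of the discrete subgroup $\bar Z/\bar Z^0$ of $(G/N)/\bar Z^0$. By tameness, this subgroup has no nonzero vector shorter than the radius of $\mathfrak b$. The basis dual to a reduced basis is therefore uniformly bounded. So this character also extends with uniformly bounded differential.

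Consequently $\kappa=e^{i\sigma}|_Z$ for some $\sigma$ in a compact ball $\Pi\subset\mathfrak n^\perp$ that depends only on $G$.

The rigged point $p'=(x-\sigma,\chi e^{-i\sigma})$ has $E_{p'}=E_p$ and $\theta_{p'}=e^{-i\sigma}\theta_p$. Passing from $p$ to $p'$ replaces $\nu^kh$ by $\kappa^{-1}\nu^kh$. This takes values in the closed group $\ker\epsilon$, which meets $\mathbb T$ trivially. Thus (BS) holds, and $\Gamma$ is incident with $p'$. By Theorem A, $x-\sigma\in\operatorname{Sp}(U)$. ∎
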